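# Local universality and CLT for linear spectral statistics of sample correlation matrices with infinite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be the sample correlation matrix of a $p\times n$ data matrix with i.i.d. entries, where $p\asymp n$. The central limit theorem (CLT) for its linear spectral statistics (LSS) keeps its classical form only down to tail index $3$, and the Marčenko–Pastur law fails below tail index $2$. We prove that on short scales universality holds down to index $1$. Assuming only that the entries are non-degenerate and have a finite moment of some order $\alpha>1$, we show that: (i) a typical block of $n^\kappa$ consecutive eigenvalues has the same shape distribution as a GOE block, with a polynomial error; (ii) the LSS within such blocks obey the universal CLT; (iii) the eigenvalue spacings follow the Gaudin–Mehta law. No symmetry, smoothness or regular variation is needed. These results follow from a theorem that does not require independent entries. It applies to a deterministic matrix whose rows are shuffled independently, under a size condition with the optimal exponent. The proof uses neither a local law nor a limiting spectral distribution.

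## 1 Introduction

### 1.1 Problem motivation and related studies

Many procedures of multivariate analysis depend on the eigenvalues of a sample correlation matrix $R$. Since $R$ is self-normalized, one hopes that its spectrum fluctuates as in the Gaussian case under very weak moment conditions.

For global statistics the limits of this hope are known. Gao, Han, Pan and Yang [17] proved the CLT for $\operatorname{tr}f(R)$ under a finite fourth moment. Li, Pan, Xie and Zhou [25], whose paper is our starting point, showed for regularly varying entries that this CLT persists exactly when $x^3\mathbb P(|\xi|>x)\to0$. For heavier tails the fluctuations of $\operatorname{tr}R^2$ are non-universal [12, 19], and outliers appear [24, 27]. Below index $2$ even the limiting spectral distribution changes [20].

Local statistics appear to be more robust. Plerou et al. [31] observed GOE spacings in correlation matrices of stock returns, which are heavy-tailed. For light tails, bulk universality is known for covariance matrices [30, 33], and edge universality for correlation matrices [3, 29].

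The closest heavy-tailed results concern symmetric matrices with independent entries. Aggarwal [1] proved bulk universality under $2+\epsilon$ moments. Aggarwal, Lopatto and Yau [2] proved it for symmetric laws close to an $\alpha$-stable law, $1<\alpha<2$. These proofs start from a local law, as does the recent approach through loop equations [7]. We know of no published result on bulk spacings or mesoscopic LSS of correlation or covariance matrices with infinite variance.

In this paper we prove local universality for every non-degenerate law with a moment of order greater than one. In this generality the empirical spectral distribution need not converge, and the eigenvalue spacing may vary along the spectrum by powers of $n$.

### 1.2 Matrix model and main results

Let $X$ be a $p\times n$ matrix with rows $x_j$. The sample correlation matrix is $R=YY^{\mathsf T}$, where $Y$ has rows $x_j/\|x_j\|$. Pearson's matrix is obtained by first centering each row at its sample mean. Spearman's matrix is Pearson's matrix of the ranks within rows. Zero rows are left as zero.

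Put $N=\min(p,n)$, and let $\lambda_1\le\dots\le\lambda_N$ be the $N$ largest eigenvalues of the matrix under study. The *shape* of $\ell$ consecutive gaps of an ordered vector $x$ is
$$\mathbf g_k^\ell(x)=\Big(\frac{x_{k+i}-x_{k+i-1}}{x_{k+\ell}-x_k}\Big)_{i=1}^{\ell}.$$
It lies in the simplex $\Sigma_\ell$ of probability vectors, and we set it equal to $(1/\ell,\dots,1/\ell)$ if the denominator vanishes. Let $\mu_1<\dots<\mu_N$ be the GOE eigenvalues, with density proportional to $e^{-\|\mu\|^2/2}\prod_{i<j}(\mu_j-\mu_i)$.

#### 1.2.1 Main assumptions

**Assumption 1.1.** $n/p\to\phi\in(0,\infty)$.

**Assumption 1.2.** The entries of $X$ are i.i.d. copies of a non-constant random variable $\xi$, and $\mathbb E|\xi|^\alpha<\infty$ for some $\alpha>1$.

Our general model is the following. A *shuffled matrix* is $Y=A+Z$, where $A$ is deterministic with rows $A_j$, and $Z_{j,\pi_j(a)}=\zeta_{ja}$. Here the $\zeta_j\in\mathbb R^n$ are deterministic and the $\pi_j$ are independent uniform permutations. For $\zeta$ with order statistics $\zeta_{(1)}\le\dots\le\zeta_{(n)}$, define the interquantile range
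$$\operatorname{spr}_m(\zeta)=\zeta_{(n+1-m)}-\zeta_{(m)}.$$

**Assumption 1.3.** Fix $\theta\in(0,1/5)$ and $\epsilon\in(0,1)$, and put $m=\lceil\theta n\rceil$. All but at most $N^{1-\epsilon}$ rows are *regular*, meaning that
$$\operatorname{spr}_{2m}(\zeta_j)\ge1,\qquad \|A_j\|+\|\zeta_j\|\le N^{1-\epsilon}.\tag{1.1}$$

Nothing is assumed about the other rows.

#### 1.2.2 Main results

**Theorem 1.4 (Shuffled matrices).** *Under Assumptions 1.1 and 1.3 there is $\kappa_0=\kappa_0(\epsilon)>0$ with the following property. Fix $\kappa\in(0,\kappa_0]$ and put $\ell=\lfloor N^\kappa\rfloor$. For every $F:\Sigma_\ell\to[-1,1]$ with $|F(\mathbf g)-F(\mathbf g')|\le\ell^2\|\mathbf g-\mathbf g'\|_1$, the eigenvalues of $YY^{\mathsf T}$ satisfy*
$$\mathbb E\,\Big|\frac1N\sum_{k=1}^{N-\ell}\Big(F\big(\mathbf g_k^\ell(\lambda)\big)-\mathbb EF\big(\mathbf g_k^\ell(\mu)\big)\Big)\Big|\le\frac C\ell .\tag{1.2}$$
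*The constant $C$ does not depend on $A$, the $\zeta_j$ or $F$.*

**Theorem 1.5 (Sample correlation matrices).** *Under Assumptions 1.1 and 1.2, the bound (1.2) holds for all sufficiently small $\kappa>0$ for $R$, for Pearson's matrix and for $XX^{\mathsf T}$. It holds for Spearman's matrix whenever $\xi$ has a continuous distribution, with no moment condition.*

Define the local mean gap $\bar g_k=(\lambda_{k+\ell}-\lambda_k)/\ell$ and the midpoint $E_k=(\lambda_k+\lambda_{k+\ell})/2$. With $r=N^{\kappa/2}$, the local LSS is
$$\mathcal L_k(f)=\sum_{i}f\Big(\frac{\lambda_i-E_k}{r\,\bar g_k}\Big)-r\int f .$$
For compactly supported $f$ and large $N$ this is a function of $\mathbf g^\ell_k(\lambda)$, which also defines it when $\bar g_k=0$.

**Theorem 1.6 (CLT for LSS and spacing law).** *In the setting of Theorem 1.4 or 1.5, the following hold weakly in probability.*

*(i) For every $f\in C_c^\infty(\mathbb R)$,*
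$$\frac1N\sum_{k}\delta_{\mathcal L_k(f)}\longrightarrow \mathrm N\Big(0,\ \frac1{2\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy\Big).$$

*(ii) For fixed $q$, the empirical distribution of the vectors $\big((\lambda_{k+i}-\lambda_{k+i-1})/\bar g_k\big)_{i=1}^q$ converges to the Gaudin–Mehta law of $q$ consecutive gaps of the $\mathrm{Sine}_1$ process of unit intensity.*

**Remark 1.7.** The critical index $3$ of [25] is therefore a feature of large scales. On short scales the universal CLT holds with infinite variance, and its centering and scaling are read off the data. Theorem 1.4 also covers variables with different distributions, arbitrary signals $A$ in covariance matrices subject to (1.1), and the permutation null of parallel analysis [9].

**Remark 1.8.** The exponent in (1.1) is optimal. Theorem 1.4 becomes false if the norm bound is replaced by $CN^{1+\epsilon}$; see Section 4.4.

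Three limitations should be noted. Our statements concern typical positions in the spectrum, whereas [1, 2] treat each fixed energy for their ensembles. The constant $\kappa_0$ is small and not optimized. We prove nothing about i.i.d. entries with tail index at most one; for Lévy matrices, Poisson statistics are predicted in part of the spectrum below index one [34].

### 1.3 Proof strategies

(1) *Gaussian divisible model.* Existing results, such as [23], need regular initial data. We observe that the density of a Gaussian divisible matrix, averaged over rotations, is a Gaussian times a log-convex function. We run its Langevin dynamics and that of the GOE with the same Brownian motions. Convexity forces the gaps of the two systems to be nearly ordered on most blocks. Two ordered blocks of equal width coincide, which gives universality for arbitrary initial data.

Coupling by common noise comes from [6], and the monotonicity of gaps under it appears in [28, 35]. The use of sign changes is modeled on Liggett's argument for the exclusion process [26].

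(2) *Delocalization.* If many eigenvalues lie close to an energy, Schur's formula and a small-ball estimate bound the diagonal of the resolvent there. For independent entries this idea goes back to [5, 14]. Here the randomness comes from transpositions within rows, which preserve the self-normalization exactly.

(3) *Green function comparison.* We shrink the central entries of each row and add Gaussian noise at a matching rate. A transposition identity shows that the two effects cancel. Exchangeability is used in related ways in [4, 11], and smoothed eigenvalues in [22].

(4) *Summation over scales.* We treat each dyadic block width separately. All errors are polynomially small, so they can be summed.

### 1.4 Organization

Section 2 collects preliminary estimates. Section 3 states the main steps and derives Theorems 1.4 and 1.5. Section 4 contains the remaining proofs.

### 1.5 Convention

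The constants $c,C>0$ may change from line to line, and $N$ is large. An event has *high probability* if its complement has probability $O(N^{-D})$ for every $D$. We index rows by $j$ and columns by $u$, and write $U_{xy}=x^{\mathsf T}Uy$ for vectors $x,y$. The matrix $\Gamma$ is $p\times n$ with independent standard Gaussian entries.

## 2 Preliminaries

**Definition 2.1 (Control parameters).** Let $\kappa\le\kappa_0=c_0\epsilon$, where $c_0$ is a small absolute constant, and set
$$L=\ell^{13},\quad \omega=\ell^{-3},\quad B=L^2,\quad T=L^4,\quad \eta=L^{-5},\quad \sigma=N^{\epsilon/10}.$$
We write $a\prec b$ if $|a|\le L^Cb$ for an absolute constant $C$. By the choice of $c_0$, all such powers of $L$ below are smaller than $\sigma^{1/4}$.

Let $\mathcal K=L\mathbb Z\cap[L^2,N-L^2]$. For $k\in\mathcal K$, *block $k$* of an ordered vector $x$ is $(x_k,\dots,x_{k+L})$, and its *width* is $x_{k+L}-x_k$.

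### 2.1 Linearization

Let $s_1\le\dots\le s_N$ be the singular values of $Y$. For $E\in\mathbb R$ put
$$H=\begin{pmatrix}0&Y\\Y^{\mathsf T}&0\end{pmatrix},\quad G_w=(H-w)^{-1},\quad G=G_{E+\mathrm i},\quad K=\operatorname{Im}G,\quad M=K^{1/2}.$$
Thus $K=((H-E)^2+1)^{-1}$. For unit vectors $x$,
$$K\le M\le I,\qquad M_{xx}\le K_{xx}^{1/2},\qquad \sum_{E\in\mathbb Z\cap[0,N^2]}M\le (C\log N)\, I.\tag{2.1}$$
The partial traces over column and row indices satisfy
$$\operatorname{tr}_cG_w-\operatorname{tr}_rG_w=(p-n)/w.\tag{2.2}$$

Let $x$ be a unit vector with $H_{xx}=0$. Let $G^{(x)}$ be the resolvent at $E+\mathrm i$ of the compression of $H$ to $x^\perp$, extended by zero, and put $K^{(x)}=\operatorname{Im}G^{(x)}$. Schur's formula gives
$$|G_{xx}|^{-1}\ge(Hx)^{\mathsf T}K^{(x)}(Hx),\qquad G-G^{(x)}=\frac{Gxx^{\mathsf T}G}{G_{xx}}.\tag{2.3}$$
The last matrix has rank one and norm at most $2$. So any partial traces of $K$ and $K^{(x)}$ differ by at most $2$.

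### 2.2 Shuffled matrices

**Lemma 2.2 (Delocalization).** *Let $Y=A+Z$ be a shuffled matrix with arbitrary $A$, and fix $E$. The following hold with high probability.*

*(a) Suppose that $\operatorname{spr}_m(\zeta_j)\ge\varsigma>0$ and $\|\zeta_j\|\le N^C\varsigma$ for a given row $j$. If $\operatorname{tr}_cK\ge\log^6N$, then $|G_{jj}|\le2\varsigma^{-2}$.*

*(b) Suppose that all rows satisfy these two bounds. If $\operatorname{tr}_rK\ge\log^6N$, then $K_{uu}\le C(\varsigma^{-2}+N^{-1}\operatorname{tr}K)$ for every column $u$.*

**Lemma 2.3 (Discrepancy).** *Let $\mathcal S_j$ be at most $p$ independent uniform subsets of $\{1,\dots,n\}$ of size $2m$. Put $\varphi_{ju}=\frac n{2m}\mathbf 1(u\in\mathcal S_j)-1$. With high probability, for all real vectors $f,g$ simultaneously,*
$$\Big|\sum_{j,u}\varphi_{ju}f_jg_u\Big|\le C\log N\Big(\sqrt{\|f\|_1\|f\|_\infty}\,\|g\|_1+\|f\|_1\sqrt{\|g\|_1\|g\|_\infty}\Big).$$

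### 2.3 Typical GOE blocks

Let $\gamma_i$ be the $i/N$-quantile of the semicircle law $\varrho$ on $[-2,2]$. The rigidity theorem [16] states that, for every $\epsilon'>0$, with high probability,
$$\big|\sqrt{2/N}\,\mu_i-\gamma_i\big|\le N^{\epsilon'-2/3}\min(i,N+1-i)^{-1/3}\quad\text{for all }i.$$
Put $\Delta_k=\sqrt{N/2}\,(\gamma_{k+1}-\gamma_k)$, which lies in $[cN^{-1/2},C]$. It follows that, with high probability,
$$|\mu_{k+i}-\mu_k-i\Delta_k|\le\ell^{1/10}\Delta_k\qquad(k\in\mathcal K,\ 0\le i\le L).\tag{2.4}$$

Fix $F$ as in Theorem 1.4. For $\mathbf g\in\Sigma_L$, let $\mathbf g^{(i)}\in\Sigma_\ell$ be the normalization of $(g_{i+1},\dots,g_{i+\ell})$, and put
$$\bar F(\mathbf g)=\frac1L\sum_{i=0}^{L-\ell}F(\mathbf g^{(i)}).$$
Let $\mathcal G_k$ be the set of $\mathbf g\in\Sigma_L$ with the following two properties:

- every sum of $\ell$ consecutive coordinates is at least $\ell/(2L)$;
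- $|\bar F(\mathbf g)-\mathbb E\bar F(\mathbf g_k^L(\mu))|\le1/\ell$.

Write $D_k(x)$ for the $\|\cdot\|_1$-distance from $\mathbf g_k^L(x)$ to $\mathcal G_k$.

**Lemma 2.4.** *For $k\in\mathcal K$ we have $\mathbb P(\mathbf g_k^L(\mu)\notin\mathcal G_k)\le5\ell^{-5}$. Moreover, for every ordered vector $x$,*
$$\big|\bar F(\mathbf g^L_k(x))-\mathbb E\bar F(\mathbf g_k^L(\mu))\big|\le4\ell^2D_k(x)+1/\ell.\tag{2.5}$$

## 3 Proof sketch

By (2.5), it suffices to show that $D_k(\lambda)=O(\omega)$ for most $k$. We prove this first for Gaussian divisible matrices and then for shuffled matrices.

If $p=n$, we append a zero row to $Y$. This changes neither $N$ nor the singular values. We may therefore assume that $p\ne n$, with at most $2N^{1-\epsilon}$ irregular rows.

### 3.1 Gaussian divisible model

Let $Y'$ be an arbitrary deterministic matrix. Let $x_1<\dots<x_N$ be the singular values of $Y'+\sqrt T\,\Gamma$.

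**Theorem 3.1 (Gap coupling).** *For every $a>0$ there is a coupling of $x$ and $y=a\mu$ with the following property. Put*
$$w_i=(y_{i+1}-y_i)-(x_{i+1}-x_i),\qquad W_k^\pm=\sum_{i=k}^{k+L-1}(w_i)_\pm .$$
*Then*
$$\mathbb E\sum_{k\in\mathcal K}\frac{W_k^+W_k^-}{(x_{k+L}-x_k)(y_{k+L}-y_k)^2}\le C\Big(\frac{a\sqrt N}{T}+\frac N{\sqrt T}\Big).\tag{3.1}$$

**Proposition 3.2.** *Uniformly in $Y'$,*
$$\mathbb E\,\#\{k\in\mathcal K:\ x_{k+L}-x_k\in[\tfrac12,3],\ D_k(x)>\omega\}\le\frac{CN\log N}{L\ell^2}.$$

Both statements are proved in Section 4.2.

### 3.2 Green function comparison

**Proposition 3.3.** *Let $Y$ be a shuffled matrix in which all but $2N^{1-\epsilon}$ rows satisfy $\operatorname{spr}_{2m}(\zeta_j)\ge\sigma$ and $\|\zeta_j\|\le N^2$. Then*
$$\mathbb E\,\#\{k\in\mathcal K:\ s_k\le N^2,\ s_{k+L}-s_k\in[1,2],\ D_k(s)\ge2\omega\}\le\frac{CN\log N}{L\ell^2}.$$

**Lemma 3.4.** *Under Assumption 1.3, with high probability, all but $CN^{1-2\epsilon/5}$ blocks satisfy*
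$$s_{k+L}\le N^{1-\epsilon/2},\qquad N^{-1}\le s_{k+L}-s_k\le\sigma^{-1}.\tag{3.2}$$

Both statements are proved in Section 4.3.

### 3.3 Summation over scales

*Proof of Theorem 1.4.* Cover $[N^{-1},\sigma^{-1}]$ by $O(\log N)$ intervals $[\delta,2\delta]$ with $N^{-1}\le\delta\le\sigma^{-1}$. Apply Proposition 3.3 to each matrix $Y/\delta$. Together with Lemma 3.4, this shows that the expected number of blocks that violate (3.2) or have $D_k(s)\ge2\omega$ is at most $CN/(L\ell)$.

Among the blocks satisfying (3.2), at most one has $s_k<1/N$. At most $C\omega^{-1}\log N$ others have $s_{k+L}>(1+\omega)s_k$. On the remaining blocks, the identity
$$\lambda_{i+1}-\lambda_i=(s_{i+1}-s_i)(s_{i+1}+s_i)$$
gives $\|\mathbf g^L_k(\lambda)-\mathbf g_k^L(s)\|_1\le2\omega$.

Hence $D_k(\lambda)\le4\omega$ outside an expected fraction $C/\ell$ of the blocks, and there the left side of (2.5) is at most $17/\ell$. The indices in (1.2) that appear in no block average form a fraction $O(\ell/L+L^2/N)$. This proves (1.2). ∎

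*Proof of Theorem 1.5.* We may assume $\alpha\le2$. Put $\epsilon=(\alpha-1)/6$. Choose $a<b$ and $\theta<1/5$ such that $\mathbb P(\xi\le a)\ge3\theta$ and $\mathbb P(\xi\ge b)\ge3\theta$. With high probability, $\operatorname{spr}_{2m}(x_j)\ge b-a$ for all $j$.

Since $\|x_j\|^\alpha\le\sum_u|X_{ju}|^\alpha$, Markov's inequality gives
$$\mathbb P(\|x_j\|>n^{1-2\epsilon})\le Cn^{-2\epsilon}.$$
So with probability $1-O(N^{-\epsilon})$, at most $N^{1-\epsilon}$ rows exceed this bound.

Now condition on the order statistics of every row. The sample mean and the norm are invariant under permutations, so each model becomes a shuffled matrix with $A=0$. Assumption 1.3 holds for $X/(b-a)$. It also holds for the normalized matrices after multiplication by $n^{1-2\epsilon}/(b-a)$, because centering preserves the spread and does not increase the norm.

For Spearman's matrix, the centered ranks multiplied by $C/n$ have spread at least $1$ and norm $O(\sqrt n)$. Shapes are invariant under scaling, so Theorem 1.4 applies in each case. ∎

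## 4 Appendix

### 4.1 Proof of the results in Section 2

**A small-ball estimate.** Let $0\le Q\le I$, and let $f_i$ be orthonormal vectors with $\sum_iQ_{f_if_i}\ge\log^4N$. Let $\varsigma\le d_i\le N^C\varsigma$, and let $\varepsilon_i$ be independent uniform signs. We claim that for every vector $b$, with high probability,
$$\Big\|Q^{1/2}\Big(b+\sum_i\varepsilon_id_if_i\Big)\Big\|\ge\varsigma.\tag{4.1}$$

One dyadic class $\{i:d\le d_i<2d\}$, with $d\ge\varsigma$, carries weight $\sum Q_{f_if_i}\ge c\log^3N$. Condition on the signs outside this class. The left side of (4.1) is then a convex $2d$-Lipschitz function of the remaining signs, with second moment at least $cd^2\log^3N$.

By Talagrand's inequality [32], it deviates from its median by more than $td$ with probability at most $4e^{-ct^2}$. The median is therefore at least $cd\log^{3/2}N$, and (4.1) follows.

**Proof of Lemma 2.2.** (a) Condition on the other rows, which fixes $K^{(j)}$. By (2.3) we may assume that $\operatorname{tr}_cK^{(j)}\ge\log^6N-2$.

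Split the columns into $\lfloor n/2\rfloor$ disjoint pairs $(u_i,u_i')$. Put $f_i=(e_{u_i}-e_{u_i'})/\sqrt2$, and give pair $i$ the weight $K^{(j)}_{f_if_i}\le1$. For a uniformly random pairing, the mean total weight is
$$\frac{\lfloor n/2\rfloor}{n-1}\big(\operatorname{tr}_cK^{(j)}-n^{-1}K^{(j)}_{\mathbf 1\mathbf 1}\big)\ge\tfrac12\big(\operatorname{tr}_cK^{(j)}-1\big),$$
where $\mathbf 1$ is the all-ones vector on the columns. Fix a pairing that attains at least this value, and keep its $\lfloor m/4\rfloor$ heaviest pairs.

Reveal the entries of row $j$ of $Z$ in these pairs, one pair at a time. Call a pair *mixed* if it receives one of the $m$ largest and one of the $m$ smallest entries of $\zeta_j$. Given the past, each pair is mixed with probability at least $\theta^2/4$. By Chernoff's bound, the mixed pairs have total weight at least $c\log^6N$ with high probability.

Given the unordered contents of all pairs, the orders within the pairs are independent uniform signs. On mixed pairs the amplitude is at least $\varsigma/\sqrt2$. So (4.1) and (2.3) give $|G_{jj}|^{-1}\ge\varsigma^2/2$.

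(b) Fix $u\ne u'$ and put
$$f=(e_u-e_{u'})/\sqrt2,\qquad I_{uu'}=\{j:|Z_{ju}-Z_{ju'}|\ge\varsigma/2\}.$$
Condition on everything except the order of $Z_{ju}$ and $Z_{ju'}$ in each row. This fixes $K^{(f)}$ and $I_{uu'}$. The vector $Hf$ is then a fixed vector plus a sum of row basis vectors with independent signs. By (4.1), (2.3) and a union bound, with high probability, for all $u\ne u'$,
$$\sum_{j\in I_{uu'}}K_{jj}\ge\log^5N\quad\Longrightarrow\quad K_{ff}\le C\varsigma^{-2}.$$

Fix $u$. Each row $j$ belongs to $I_{uu'}$ for at least $m$ values of $u'$. Hence for at least $\theta n/2$ values of $u'$, the sum on the left is at least $\frac\theta2\operatorname{tr}_rK$. One of these values has $K_{u'u'}\le C\operatorname{tr}K/N$. Since $K\ge0$, we have $K_{uu}\le4K_{ff}+2K_{u'u'}$, and (b) follows. ∎

**Proof of Lemma 2.3.** By Hoeffding's bound for sampling without replacement [21], the sum $\sum_{j\in I,u\in J}\varphi_{ju}$ is centered and sub-Gaussian with variance proxy $C|I||J|$. There are at most $(p+n)^{a+b}$ pairs with $|I|=a$ and $|J|=b$. So with high probability, for all $I$ and $J$,
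$$\Big|\sum_{j\in I,u\in J}\varphi_{ju}\Big|\le\log N\,\big(|I|^{1/2}|J|+|I||J|^{1/2}\big).$$
For $f,g\ge0$, integrate this bound over the level sets of $f$ and $g$, using
$$\int_0^\infty|\{f>t\}|^{1/2}dt\le\sqrt{\|f\|_1\|f\|_\infty}.$$
The general case follows by splitting into positive and negative parts. ∎

**Proof of Lemma 2.4.** Write $g_i=\mu_{i+1}-\mu_i$. The Hessian of minus the log-density of $\mu$ dominates the quadratic form $v\mapsto\sum_i(v_{i+1}-v_i)^2/g_i^2$. The Brascamp–Lieb inequality [8] therefore gives, for functions $h$ of the gaps,
$$\operatorname{Var}h\le\mathbb E\sum_i(g_i\,\partial_{g_i}h)^2.$$
For $h=\bar F(\mathbf g_k^L(\mu))$ we have $|g_i\partial_{g_i}h|\le2\ell^3/L$, and only $L$ gaps occur. Thus $\operatorname{Var}h\le4\ell^6/L$. Chebyshev's inequality and (2.4) prove the first claim.

We use here and below the inequality
$$\Big\|\frac v{\|v\|_1}-\frac{v'}{\|v'\|_1}\Big\|_1\le\frac{2\|v-v'\|_1}{\|v'\|_1}.$$
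For $\mathbf g'\in\mathcal G_k$ it gives $\sum_i\|\mathbf g^{(i)}-\mathbf g'^{(i)}\|_1\le4L\|\mathbf g-\mathbf g'\|_1$. This implies (2.5). ∎

### 4.2 Proofs for the Gaussian divisible model

**Proof of Theorem 3.1.** After transposing if necessary, the matrices have size $N\times(N+\nu)$ with $1\le\nu\le CN$.

**I. Two stationary diffusions.** Let $O,O'$ be independent Haar orthogonal matrices. The matrix $OY'O'+\sqrt T\Gamma$ has singular values distributed as $x$. Its density is proportional to $\exp(-\|Y\|_F^2/2T+\Phi(Y))$, where
$$\Phi(Y)=\log\mathbb E\exp\big(T^{-1}\operatorname{tr}(Y^{\mathsf T}OY'O')\big).$$
The function $\Phi$ is smooth, convex and orthogonally bi-invariant, and its gradient and Hessian are bounded.

Consider the stationary diffusion
$$dY=\sqrt2\,d\mathsf B+(\nabla\Phi(Y)-Y/T)\,dt.$$
The matrices with a repeated or zero singular value form an algebraic set of codimension at least two. Brownian motion does not hit this set, and by Girsanov's theorem neither does $Y$. Itô's formula gives
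$$dx_i=\sqrt2\,d\mathsf B_i+\Big(\sum_{j\ne i}\frac1{x_i-x_j}+\mathfrak m_i+b_i-\frac{x_i}T\Big)dt,\qquad \mathfrak m_i=\sum_{j\neq i}\frac1{x_i+x_j}+\frac\nu{x_i}.$$
Here the $\mathsf B_i$ are independent Brownian motions, and $b$ is the gradient of $x\mapsto\Phi(\operatorname{diag}x)$. This function is convex and symmetric, so $b_i\le b_{i+1}$. Direct inspection gives $\mathfrak m_i\ge\mathfrak m_{i+1}\geq0$.

With the same Brownian motions, solve
$$dy_i=\sqrt2\,d\mathsf B_i+\Big(\sum_{j\ne i}\frac1{y_i-y_j}-\frac{y_i}{a^2}\Big)dt,$$
starting from an independent copy of $a\mu$. This equation has a unique strong solution without collisions [10], and the law of $a\mu$ is stationary for it.

**II. The gap equation.** Put $v=y-x$ and $c_{ij}=[(x_i-x_j)(y_i-y_j)]^{-1}>0$. The interaction terms contribute $\sum_jc_{ij}(v_j-v_i)$ to $\dot v_i$. Write $g_i^x$ and $g^y_i$ for the gaps. Since $w_i=v_{i+1}-v_i$,
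$$\dot w_i=\sum_l\mathcal A_{il}w_l-\frac{g_i^y}{a^2}+\frac{g_i^x}T+(\mathfrak m_i-\mathfrak m_{i+1})-(b_{i+1}-b_i).$$
The off-diagonal coefficients are
$$\mathcal A_{il}=\sum_{j>l}(c_{i+1,j}-c_{ij})\quad(l>i),\qquad \mathcal A_{il}=\sum_{j\le l}(c_{ij}-c_{i+1,j})\quad(l<i),$$
and the column sums are
$$\sum_i\mathcal A_{il}=-\sum_{j\le l}c_{Nj}-\sum_{j>l}c_{1j}\le0.$$

Every term in the off-diagonal sums is nonnegative. Suppose that the gaps $i\ne l$ belong to block $k$. Keeping only $j=l+1$ if $l>i$, or $j=l$ if $l<i$, we find
$$\mathcal A_{il}\ge\frac{g_i^y}{(x_{k+L}-x_k)(y_{k+L}-y_k)^2}.\tag{4.2}$$

Let $\mathcal P=\{i:w_i>0\}$. For $l\in\mathcal P$ we have $\sum_{i\in\mathcal P}\mathcal A_{il}\le0$. Hence
$$\sum_{i\in\mathcal P}(\mathcal Aw)_i\le-\sum_{i\in\mathcal P,\,l\notin\mathcal P}\mathcal A_{il}(w_l)_-\le-\mathfrak D,$$
where $\mathfrak D$ is the sum in (3.1). The last step uses (4.2) and $g_i^y\ge(w_i)_+$.

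On $\mathcal P$ we also have $g_i^x<g_i^y$. Therefore, for almost every $t$,
$$\frac d{dt}\sum_i(w_i)_+\le-\mathfrak D+\frac{y_N-y_1}T+\mathfrak m_1 .$$
Integrate over $[0,t]$, take expectations and divide by $t$. The initial value has finite mean, and both marginals are stationary. Letting $t\to\infty$, we find a deterministic time at which
$$\mathbb E\mathfrak D\le2\big(T^{-1}\mathbb E(y_N-y_1)+\mathbb E\mathfrak m_1\big).$$
The joint law at this time is our coupling. Note that $\mathbb E(y_N-y_1)\le Ca\sqrt N$.

**III. The bound on $\mathfrak m_1$.** We have $\mathfrak m_1\le\nu/x_1+\sum_{j\ge2}x_j^{-1}$. Recall that $\sum_jx_j^{-2}=\sum_jd_j^{-2}$, where $d_j$ is the distance from row $j$ to the span of the other rows. Each $d_j$ stochastically dominates $\sqrt T\chi_{\nu+1}$, where $\chi_q$ is the norm of a standard Gaussian vector in $\mathbb R^q$. Also $\mathbb E\chi_q^{-2}=1/(q-2)$.

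For $\nu\ge2$ this gives $\mathbb E[\nu/x_1]\le CN/\sqrt T$. For $\nu=1$ the same bound follows from $x_1^{-1}\le\sum_jd_j^{-1}$ and $\mathbb E\chi_2^{-1}<\infty$.

Deleting one row and using interlacing gives $\mathbb E\sum_{j\ge2}x_j^{-2}\le N/T$. By the Cauchy–Schwarz inequality, $\mathbb E\sum_{j\geq2}x_j^{-1}\le N/\sqrt T$. This proves (3.1). ∎

**Proof of Proposition 3.2.** Take a geometric grid of $O(\omega^{-1}\log N)$ values of $a$ in $[c/L,C\sqrt N/L]$. Choose it so that for every $k\in\mathcal K$ and $\mathsf X\in[\frac12,3]$, some grid point satisfies
$$|aL\Delta_k-\mathsf X|\le\omega\mathsf X/20.$$

Fix $a$ and use the coupling of Theorem 3.1. Consider a block whose width $\mathsf X=x_{k+L}-x_k$ lies in $[\frac12,3]$ and satisfies this inequality. On the event (2.4), the width $\mathsf Y=y_{k+L}-y_k$ satisfies $|\mathsf Y-\mathsf X|\le\omega\mathsf X/10$. If also $W_k^+W_k^-\le\omega^2/400$, then
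$$\sum_{i=k}^{k+L-1}|w_i|=|\mathsf Y-\mathsf X|+2\min(W_k^+,W_k^-)\le0.3\,\omega\mathsf X .$$
In that case $\|\mathbf g_k^L(x)-\mathbf g_k^L(\mu)\|_1<\omega$.

So on the event (2.4), $D_k(x)>\omega$ forces one of two things: either $\mathbf g_k^L(\mu)\notin\mathcal G_k$, or the $k$-th summand in (3.1) exceeds $c\omega^2$. By Lemma 2.4 and (3.1), the expected number of such blocks is at most
$$C\Big(\frac N{L\ell^5}+\frac N{\omega^2\sqrt T}\Big)\le\frac{CN}{L\ell^5}.$$
Summing over the grid completes the proof. ∎

### 4.3 Proofs for the Green function comparison

**Proof of Proposition 3.3.** In this proof a row is *regular* if it satisfies the hypotheses of the proposition.

**I. A smooth count of atypical blocks.** For $\operatorname{Im}w>0$ put
$$o_w=\operatorname{Im}\log\det(H-w)=\sum_{\lambda\in\operatorname{spec}H}\arg(\lambda-w),$$
with arguments in $(-\pi,0)$. The function $\mathcal N(x)=-\pi^{-1}o_{x+\mathrm i\eta}-\max(p,n)$ is increasing. For $x>0$ it differs from $\#\{i:s_i\le x\}$ by at most $\sum_{\lambda}\min(1,\eta/|\lambda-x|)$.

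Fix a smooth nondecreasing $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $E\in\mathcal E:=\mathbb Z\cap[N/B,N^2]$ define
$$\hat s_i=-4+\int_{-4}^4\chi\big(i-\mathcal N(E+x)\big)\,dx .$$
These numbers are nondecreasing in $i$. With the exact counting function in place of $\mathcal N$, the formula returns $s_i-E$ clipped to $[-4,4]$. So $\hat s_i$ differs from the clipped value by at most $C\eta\log(1/\eta)\operatorname{tr}M$.

Call $E\in\mathcal E$ *good* if $\operatorname{tr}M\le B$. At a good energy the error just described is at most $L^{-2}$. By (2.1), all but $CN\log N/B$ integers in $[0,N^2]$ are good energies.

Let $\mathcal B_k$ be the set of ordered vectors $(x_0,\dots,x_L)$ such that $x_0\in[0,1]$, $x_L-x_0\in[1,2]$, and the shape is at distance at least $2\omega$ from $\mathcal G_k$. By mollification, choose a smooth $f_k:\mathbb R^{L+1}\to[0,1]$ with these properties:

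- $f_k=1$ within sup-distance $L^{-2}$ of $\mathcal B_k$;
- $f_k=0$ beyond sup-distance $3L^{-2}$ from $\mathcal B_k$;
- its partial derivatives of order at most three are $\prec1$.

Let $\chi_B:\mathbb C\to[0,1]$ be a smooth cutoff that equals $1$ on $|z|\le B$ and $0$ on $|z|\ge2B$. Put
$$\Theta_E=\chi_B(\operatorname{tr}G)\sum_{k\in\mathcal K}f_k(\hat s_k,\dots,\hat s_{k+L}),\qquad\Theta=\sum_{E\in\mathcal E}\Theta_E .$$
The blocks that contribute to $\Theta_E$, or to its derivatives, occupy non-overlapping subintervals of $[-4,4]$ of length at least $\frac12$. So there are at most $16$ of them.

Consequently, for every matrix, the count in Proposition 3.3 is at most $\Theta+CN\log N/B$. Conversely, $\Theta$ is at most $C$ times the count in Proposition 3.2, plus $CN\log N/B$. It therefore suffices to construct $\widetilde Y\overset d=Y'+\sqrt T\Gamma$, with $Y'$ independent of $\Gamma$, such that
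$$|\mathbb E\Theta(Y)-\mathbb E\Theta(\widetilde Y)|\prec N\sigma^{-1/2}.\tag{4.3}$$

**II. Derivatives.** On the support of $\Theta_E$ we have $\hat s_k>-4$ and $\hat s_{k+L}<4$ for some $k$. Hence
$$L-1\le\mathcal N(E+4)-\mathcal N(E-4)\le C\operatorname{tr}K.$$
Call $E$ *active* if $\operatorname{tr}K\ge c_1L$ and $|\operatorname{tr}G|\le3B$, for a small constant $c_1$. A rank-one change of $Y$ changes $\operatorname{tr}G$ by at most $4$. So if $E$ is not active, all derivatives of $\Theta_E$ vanish at $Y$ and at every rank-one perturbation of $Y$. From now on, $E$ is active.

Let $\mathcal D=\{w:|\operatorname{Re}w-E|\le4,\ \eta\le\operatorname{Im}w\le2\}$. For $w\in\mathcal D$ we have, as functions of $H$,
$$|G_w|\prec M,\qquad 0\le\operatorname{Im}G_w\prec K,\qquad|G_w-G|\prec K.\tag{4.4}$$
Since $E\ge N/B$, identity (2.2) gives
$$|\operatorname{tr}_cG_w|\prec1,\qquad \operatorname{tr}K\prec1,\qquad\min(\operatorname{tr}_rK,\operatorname{tr}_cK)\ge c_1L/3.\tag{4.5}$$

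The function $o_w$ is harmonic, and $\operatorname{tr}G=-2\mathrm i\,\partial_wo_w$ at $w=E+\mathrm i$. So $\operatorname{tr}G$ is an integral of $o_w$ over a circle in $\mathcal D$. Thus $\Theta_E$ is a smooth function of the family $(o_w)_{w\in\mathcal D}$. Its first three derivatives with respect to this family are signed measures on $\mathcal D$, $\mathcal D^2$ and $\mathcal D^3$, of total variation $\prec1$.

For $v\in\mathbb R^n$, let $\partial_{jv}$ denote the derivative in $Y$ in the direction $e_jv^{\mathsf T}$. Then
$$\partial_{jv}o_w=2\operatorname{Im}(G_w)_{jv},\qquad \partial_{jv}\partial_{jv'}o_w=-2\operatorname{Im}\big[(G_w)_{jv}(G_w)_{jv'}+(G_w)_{jj}(G_w)_{vv'}\big].$$
By the chain rule, $\partial_{jv}\partial_{jv'}\Theta_E$ is an integral of terms
$$U_{jv}U'_{jv'}\qquad\text{and}\qquad U_{jj}U'_{vv'}.\tag{4.6}$$
The integrating measure has total variation $\prec1$ and does not depend on $j,v,v'$. Each of $U,U'$ is the real or imaginary part of a resolvent at a point of $\mathcal D$, and at least one is an imaginary part.

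Put $q_j(v)=K_{jj}M_{vv}+M_{jj}K_{vv}$. By (4.4), the Cauchy–Schwarz inequality and (2.1),
$$|\partial_{jv}\partial_{jv'}\Theta_E|\prec q_j(v)+q_j(v'),\qquad \sum_{E\text{ active}}\sum_{j,u}q_j(e_u)\prec N.\tag{4.7}$$

**III. Irregular rows.** We first add independent $\mathrm N(0,t)$ noise to the entries of the irregular rows, for $0\le t\le\sigma^2$. The $t$-derivative of $\mathbb E\Theta$ is $\frac12\sum_{j\text{ irr}}\sum_u\mathbb E\partial_{ju}^2\Theta$. By (4.4) and (4.5),
$$\Big|\sum_uU_{ju}U'_{ju}\Big|\le\|Ue_j\|\,\|U'e_j\|\prec K_{jj},\qquad|U_{jj}\operatorname{tr}_cU'|\prec M_{jj}.$$
Summing over $E$ with (2.1), the derivative is $\prec N^{1-\epsilon}$. The total change is $\prec\sigma^2N^{1-\epsilon}\le N\sigma^{-1/2}$. We keep this noise, of variance $\sigma^2$, from now on.

**IV. The interpolation on regular rows.** Fix a regular row $j$ and put $\sigma_j=\operatorname{spr}_m(\zeta_j)$. Let $P$ and $Q$ be the sets of labels whose entries in $\zeta_j$ have ranks in $(n-2m,n-m]$ and $(m,2m]$, respectively. For $a\in P$ and $b\in Q$, the difference $d_{ab}=\zeta_{ja}-\zeta_{jb}$ lies in $[\sigma,\sigma_j]$. Define
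$$\psi_j=\frac n{2m^2}\sum_{a\in P,\,b\in Q}\frac{e_a-e_b}{d_{ab}},\qquad\text{so that}\quad\|\psi_j\|_\infty\le C/\sigma .$$

For $0\le t\le T$, let $Y_t$ be obtained by replacing $\zeta_j$ with $\zeta_j-t\psi_j$ and adding $\sqrt t\,\Gamma_j$, in every regular row. Since $\sigma^2\ge T$, the matrix $\widetilde Y=Y_T$ has the required Gaussian component in all rows.

Put $f=f_{ab}=e_{\pi_j(a)}-e_{\pi_j(b)}$ and $h_{ab}(\tau)=\Theta(Y_t+\tau e_jf^{\mathsf T})$. Then
$$\frac d{dt}\mathbb E\Theta(Y_t)=\sum_{j\text{ reg}}\mathbb E\Big[\frac12\sum_u\partial_{ju}^2\Theta-\frac n{2m^2}\sum_{a,b}\frac{h'_{ab}(0)}{d_{ab}}\Big].$$

Exchanging $\pi_j(a)$ and $\pi_j(b)$ preserves the joint law. It sends $f$ to $-f$ and $Y_t$ to $Y_t-d\,e_jf^{\mathsf T}$, where $0<d\le d_{ab}$ and $d=d_{ab}(1+O(T\sigma^{-2}))$. Hence
$$\mathbb Eh'_{ab}(0)=\tfrac12\mathbb E\big[h'_{ab}(0)-h'_{ab}(-d)\big]=\tfrac d2\,\mathbb Eh_{ab}''(0)+O\Big(d^2\,\mathbb E\sup_{|\tau|\le\sigma_j}|h'''_{ab}(\tau)|\Big).$$

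Let $v_j$ and $v_j'$ be the indicator vectors of $\pi_j(P)$ and $\pi_j(Q)$, and put $\mathcal S_j=\pi_j(P\cup Q)$. Then
$$\sum_{a,b}h''_{ab}(0)=m\sum_{u\in\mathcal S_j}\partial_{ju}^2\Theta-2\,\partial_{jv_j}\partial_{jv_j'}\Theta .$$
With $\varphi$ as in Lemma 2.3, we obtain
$$\Big|\frac d{dt}\mathbb E\Theta(Y_t)\Big|\le C\,\mathbb E\big(|\mathrm I_1|+|\mathrm I_2|+\mathrm I_3+\mathrm I_4\big),$$
where, with $j$ running over the regular rows,
$$\mathrm I_1=\sum_{j,u}\varphi_{ju}\partial_{ju}^2\Theta,\qquad \mathrm I_2=\frac1n\sum_j\partial_{jv_j}\partial_{jv_j'}\Theta,$$
$$\mathrm I_3=\frac T{n\sigma^2}\sum_{j,a,b}|h_{ab}''(0)|,\qquad \mathrm I_4=\frac1n\sum_{j,a,b}\sigma_j\sup_{|\tau|\le\sigma_j}|h'''_{ab}(\tau)|.$$

**V. Estimates of the four terms.** We first apply Lemma 2.2 to $Y_t$. In the regular rows, condition on the Gaussian noise. The spread $\operatorname{spr}_m$ is still at least $\sigma_j$, since $\psi_j$ vanishes outside $P\cup Q$.

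In the irregular rows, condition on the original entries and on the order statistics of the added noise. With high probability this noise has spread at least $c\sigma$ and norm at most $N^2$. For these rows put $\sigma_j=\sigma$.

Thus Lemma 2.2 applies to $Y_t$, and to $Y_t$ with any one row deleted. By (4.5) and (2.1), with high probability, for all active $E$, all rows $j$ and all columns $u$,
$$|G_{jj}|\le C\sigma_j^{-2},\qquad K_{uu}+K^{(j)}_{uu}\le C\sigma^{-2},\qquad M_{jj}+M_{uu}\le C\sigma^{-1}.\tag{4.8}$$
We work on this event, intersected with that of Lemma 2.3. On the complement, all four terms are at most $N^C$, since $\|G_w\|\le1/\eta$.

*The term $\mathrm I_1$.* Consider the terms (4.6). The diagonals of $U$ and $U'$ have sup-norm $\prec\sigma^{-1}$. The sum of absolute values is $\prec1$ for one of them, and $\prec\operatorname{tr}M$ for the other. Lemma 2.3 gives
$$\sum_{j,u}\varphi_{ju}U_{jj}U'_{uu}\prec\sigma^{-1/2}\operatorname{tr}M .$$

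For the other type of term, suppose that $U$ is the imaginary part. Write $U=\mathbb E_z[zz^{\mathsf T}]$ with an auxiliary centered Gaussian vector $z$. Write $U'=\sum_i\rho_i\mathbf w_i\mathbf w_i^{\mathsf T}$ with unit eigenvectors $\mathbf w_i$, so that $\sum_i|\rho_i|\prec\operatorname{tr}M$. The entrywise product of $z$ and $\mathbf w_i$ has $\|\cdot\|_1$-norm at most $\|z\|$ and sup-norm at most $\|z\|_\infty$. Lemma 2.3 gives
$$\sum_{j,u}\varphi_{ju}U_{ju}U'_{ju}\prec\operatorname{tr}M\cdot\mathbb E_z\|z\|^{3/2}\|z\|_\infty^{1/2}\prec\sigma^{-1/2}\operatorname{tr}M .$$
Here we used $\mathbb E_z\|z\|^2\prec1$ and $\mathbb E_z\|z\|_\infty^2\prec\sigma^{-2}$. Summing over $E$ gives $\mathrm I_1\prec N\sigma^{-1/2}$.

*The term $\mathrm I_2$.* By (4.8), $q_j(v)\le C\sigma^{-1}M_{vv}$. So (4.7) and (2.1) give
$$\mathrm I_2\prec\frac1{n\sigma}\sum_j\big(\|v_j\|^2+\|v_j'\|^2\big)\prec N\sigma^{-1}.$$

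*The term $\mathrm I_3$.* Since $q_j$ is a nonnegative quadratic form,
$$\frac1n\sum_{a,b}q_j(f_{ab})\le C\sum_uq_j(e_u).\tag{4.9}$$
By (4.7), $\mathrm I_3\prec N\sigma^{-2}$.

*The term $\mathrm I_4$.* Fix $j$ and $f=f_{ab}$. By (2.3) and (4.8),
$$|G_{jf}|^2=|G_{jj}|\,\big|G_{ff}-G^{(j)}_{ff}\big|\le C\sigma_j^{-2}\sigma^{-1}.$$
Along the perturbation $\tau e_jf^{\mathsf T}$, a $2\times2$ determinant identity gives
$$o_w(\tau)-o_w(0)=\operatorname{Im}\log(1+2\tau\beta_1+\tau^2\beta_2),$$
where
$$\beta_1=(G_w)_{jf},\qquad\beta_2=(G_w)_{jf}^2-(G_w)_{jj}(G_w)_{ff}$$
are evaluated at $\tau=0$. Put
$$\Lambda=\min\big(\sqrt{M_{jj}M_{ff}},\ \sigma_j^{-1}\sigma^{-1/2}\big),\qquad\bar q=\min\big(q_j(f),\Lambda^2\big).$$
By (4.4) and (4.8),
$$|\beta_1|\prec\Lambda,\qquad|\beta_2|\prec\Lambda^2,\qquad|\operatorname{Im}\beta_1|^2+\Lambda|\operatorname{Im}\beta_1|+|\operatorname{Im}\beta_2|\prec\bar q .$$
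In the last bound we used $|\operatorname{Im}\beta_1|\prec\sqrt{K_{jj}K_{ff}}\le C\Lambda$.

For $|\tau|\le\sigma_j$, the quantity $|\tau|(|\beta_1|+|\beta_2|^{1/2})$ is $o(1)$, so we may expand the logarithm. The coefficient of $\tau^i$ is a real polynomial in $\beta_1,\beta_2$, of degree $i$ when these have degrees $1$ and $2$. The absolute values of its coefficients sum to at most $C3^i$. Taking imaginary parts term by term gives, uniformly in $|\tau|\le\sigma_j$,
$$|o_w'|\prec\bar q^{1/2},\qquad|o_w''|\prec\bar q,\qquad|o_w'''|\prec\bar q\Lambda .$$
By the chain rule, the third $\tau$-derivative of $\Theta_E$ is $\prec q_j(f)\Lambda$. Since $\sigma_j\Lambda\le\sigma^{-1/2}$, the bounds (4.9) and (4.7) give $\mathrm I_4\prec N\sigma^{-1/2}$.

Finally, integrate over $t\in[0,T]$ and recall that $T\prec1$. This proves (4.3) and the proposition. ∎

**Proof of Lemma 3.4.** The regular rows have total squared norm at most $pN^{2-2\epsilon}$. The other rows contribute rank at most $2N^{1-\epsilon}$. So at most $CN^{1-\epsilon}$ singular values exceed $N^{1-\epsilon/2}$. Below this level, at most $\sigma N^{1-\epsilon/2}=N^{1-2\epsilon/5}$ blocks have width greater than $1/\sigma$.

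It remains to count the blocks below this level whose width is less than $1/N$. Apply Lemma 2.2(a) to the matrix $NY$, with $\varsigma=N$, at all integers $E\in[0,N^2]$.

Such a block lies, after rescaling, within distance $2$ of one of these integers. There $\operatorname{tr}_cK\ge cL$, and therefore $\sum_{j\text{ reg}}K_{jj}\le C/N$. So each left singular vector belonging to the block has at least half of its squared norm on the irregular rows. These vectors are orthonormal, so there are at most $4N^{1-\epsilon}$ of them in total. ∎

### 4.4 Proofs for the CLT and the spacing law

**Proof of Theorem 1.6.** Both statistics are functions of $\mathbf g_k^\ell$ with Lipschitz constant $o(\ell^2)$. Compose them with a bounded Lipschitz test function and apply (1.2). It then suffices to identify the limiting law for the GOE, averaged over $k$. We rescale the GOE so that its limiting spectrum is $[-2,2]$.

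For (ii), rigidity shows that $N\varrho(\gamma_k)\bar g_k\to1$ in probability in the bulk. The claim is then the classical convergence of GOE gaps to the Gaudin–Mehta law; see [13] and [15, Theorem 2.2].

For (i), put
$$\mathcal Z(E,h)=\sum_if\Big(\frac{\mu_i-E}h\Big)-N\int f\Big(\frac{x-E}h\Big)\varrho(x)\,dx .$$
We use the mesoscopic CLT of He and Knowles [18]. For fixed $E\in(-2,2)$, $\gamma\in(0,1)$ and $h=N^{-\gamma}$, it states that $\mathcal Z(E,h)$ converges to the Gaussian law in (i). A constant factor in $h$ can be absorbed into $f$ without changing the variance.

Fix $E$ and put $h=r/(N\varrho(E))$. Choose $k$ with $\gamma_{k+\lfloor\ell/2\rfloor}\le E<\gamma_{k+\lfloor\ell/2\rfloor+1}$. By rigidity, with high probability,
$$|E_k-E|\le C\ell^{1/10}/N,\qquad r\bar g_k=h\big(1+O(\ell^{-9/10})\big).$$
Rigidity and integration by parts also bound both partial derivatives of $\mathcal Z$ near $(E,h)$ by $C\ell^{1/10}/h$. Hence
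$$\mathcal L_k(f)=\mathcal Z(E,h)+O\big(\ell^{1/5}/r+r\ell^{-9/10}\big)=\mathcal Z(E,h)+o(1).$$
Integrating over $E$ against $\varrho$ gives weight $1/N$ to each index $k$, apart from $O(\ell)$ indices at the edges. Bounded convergence completes the proof. ∎

**Proof of the claim in Remark 1.8.** Let $p=n=N$ and $A=\operatorname{diag}(a_j)$ with $a_j=N^\epsilon(N+j)$. Let each $\zeta_j$ have entries $\pm1$, with the two signs as equally frequent as possible. Let $H_0$ and $V$ be the linearizations of $A$ and $Z$. In the eigenbasis of $H_0$, the entries of $V$ are bounded by $1$.

If $x$ is at distance at least $N^{\epsilon/2}$ from the spectrum of $H_0$, then
$$\big\||H_0-x|^{-1/2}V|H_0-x|^{-1/2}\big\|_F\le\operatorname{tr}|H_0-x|^{-1}\le CN^{-\epsilon/2}<1 .$$
So $x$ is not an eigenvalue of $H_0+tV$ for any $t\in[0,1]$. By continuity, $|s_j-a_j|\le N^{\epsilon/2}$ for all $j$. All unfolded gaps therefore tend to $1$, which contradicts Theorem 1.6(ii). ∎
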